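\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}

\def\C{{\bf C}}
\def\Q{{\bf Q}}
\def\R{{\bf R}}
\def\N{{\bf N}}
\def\P{{\bf P}}
\def\cO{{\mathscr O}}
\def\cJ{{\mathscr J}}
\def\cE{{\mathscr E}}
\def\cF{{\mathscr F}}
\def\cG{{\mathscr G}}
\def\cV{{\mathscr V}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Sym}{Sym}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{rema}[theo]{Remark}
\newtheorem{exam}[theo]{Example}

\begin{document}
\title[Varieties over a locally symmetric base]{On varieties of maximal Albanese dimension over a locally symmetric base}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

By a {\em locally symmetric variety} we mean a compact quotient $S=\Gamma\backslash D$ of a bounded symmetric domain $D$ by a torsion-free lattice $\Gamma\subset\Aut(D)^0$. We call $S$ {\em irreducible} if $\Gamma$ is an irreducible lattice; the domain $D$ may still be a product. Locally symmetric varieties and varieties of maximal Albanese dimension are the two basic classes of varieties with generically large fundamental group (\cite{K2}).

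In the second class, pluricanonical maps stabilize at a level which is independent of the dimension. After the work of Chen and Hacon (\cite{CH}), Jiang proved in \cite{J} that $\phi_{5K_X}$ is a model of the Iitaka fibration, and Jiang, Lahoz and Tirabassi obtained the optimal value $4$ in \cite{JLT}. These proofs rest on twisting by topologically trivial line bundles.

This method does not apply to the first class: if $S$ is irreducible of rank at least $2$, all its finite \'etale covers have irregularity $0$. The bounds that we know in the literature either require a large injectivity radius (\cite{HT}, \cite{Y}) or grow with the dimension, quadratically in \cite{AS} and linearly in the recent paper \cite{H}. We show that one constant works for all domains and all irreducible lattices.

\medskip
\noindent{\bf Theorem 1} {\em If $S$ is an irreducible locally symmetric variety, of any dimension and any rank, then $\phi_{mK_S}$ is birational onto its image for all $m\geq 10^4$.

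More precisely, it is defined and injective outside the union of the proper totally geodesic subvarieties of positive dimension.}
\medskip

In classical language, the quotients of automorphic forms for the $10^4$-th power of the Jacobian factor generate the field of automorphic functions. The two classes can then be treated together.

\medskip
\noindent{\bf Theorem 2} {\em Let $f:X\to S$ be a surjective morphism from a smooth projective variety onto a product of irreducible locally symmetric varieties. Assume that the components of a general fiber have maximal Albanese dimension. Then $\phi_{mK_X}$ is a model of the Iitaka fibration of $X$ for all $m\geq10^4$.}
\medskip

When $S$ is a point, this is Jiang's theorem with a larger constant. When $f$ is \'etale, it covers all compact Shimura varieties of neat level. It follows from an extension theorem which makes no assumption on the fibers (Theorem \ref{lift}).

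We have not tried to optimize the constant. Nor do we settle the wider question of a uniform bound for all varieties of general type with generically large fundamental group.

The proof has two parts. The first halves the dimension of a log canonical center at a controlled cost. It adapts the minimization method of OpenAI's proof of Fujita's freeness conjecture (\cite{OA}), from which we take the exponential functional, its variation along the center, and the specialization through a flag variety. What we add is that the cost depends on the dimension of the previous center, not on that of the ambient variety. Paying once per halving is an idea borrowed from work on covering radii of lattices (\cite{RR}).

The second part shows that these costs decrease geometrically, because subvarieties of small dimension through a very general point have very large degree. Here we use the Ax--Schanuel theorem of \cite{MPT}. Its use to exclude degenerate intersections is familiar; see for instance \cite{EZ} and \cite{GMST}.

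Section 1 proves Theorem 1, granting the degree estimate, which is the subject of Section 2. Section 3 contains examples on the scope of the hypotheses, and Theorem 2 is proved in Section 4. All varieties are complex, and subvarieties are closed and irreducible.

\section{Proof that $\phi_{mK_S}$ is birational}

Let $S=\Gamma\backslash D$ be irreducible of dimension $n$. If $D$ is a ball, set $\Sigma=\emptyset$. Otherwise $\Gamma$ is arithmetic (\cite{Ma}), and $S$ is a connected Shimura variety with $\Q$-simple adjoint group. In that case let $\Sigma$ be the union of the weakly special (equivalently, totally geodesic) subvarieties other than points and $S$.

Each of these is a fiber $S_1\times\{s\}$ in a special subvariety which is, up to a finite map, a product $S_1\times S_2$ (\cite{Mo}, \S4). There are countably many special subvarieties, and those which occur here are different from $S$ by $\Q$-simplicity. Hence $\Sigma$ is a countable union of proper subvarieties.

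We need two lemmas. We abbreviate log canonical to lc and Kawamata log terminal to klt, and refer to \cite{L} for multiplier ideals.

\begin{lemm}\label{deg}
Let $W\not\subset\Sigma$ be a subvariety of $S$ of dimension $k\geq1$. Then $K_S^k\cdot W\geq 7^{-k}k!$. If $k\geq4$, we also have
$$K_S^k\cdot W\geq 7^{-k}k!\Big(\frac{n}{64k}\Big)^{k/16}.$$
\end{lemm}

\begin{lemm}\label{half}
Let $X$ be a smooth projective variety, and let $B$ be an effective $\R$-divisor such that $(X,B)$ is lc at a point $x$. Let $Z\ni x$ be either $X$ or an lc center of $(X,B)$, with $d=\dim Z\geq1$. Let $L$ be an ample $\Q$-divisor such that
$$L^k\cdot W\geq(7k)^k$$
for all subvarieties $W$ with $x\in W\subset Z$ and $k=\dim W>d/2$.

Then, for all small $\eps>0$, there is an effective $\R$-divisor $\Delta\equiv L$ such that $(X,(1-\eps)B+\Delta)$ is lc at $x$ and has an lc center through $x$ of dimension at most $d/2$.
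\end{lemm}

Lemma \ref{half} is proved at the end of this section and Lemma \ref{deg} in the next one. Let us first see what they give.

\begin{prop}\label{point}
Let $x\in S\setminus\Sigma$, and let $B$ be an effective $\R$-divisor such that $(S,B)$ is klt at $x$. There exist an arbitrarily small $\eps>0$ and an effective $\R$-divisor $\Delta\equiv tK_S$, with $t<4400$, such that $(S,(1-\eps)B+\Delta)$ is lc at $x$ and has $\{x\}$ as an lc center.
\end{prop}

\begin{proof}
Starting from $Z_0=S$, we apply Lemma \ref{half} repeatedly, with $L=c_jK_S$ at step $j$, until the center is a point. The center $Z_j$ has dimension $d_j\leq 2^{-j}n$.

Since $k!\geq(k/e)^k$ and $49e<134$, Lemma \ref{deg} always allows $c_j=134$. If $d_j\geq6$, the dimensions $k$ to be tested satisfy $4\leq k\leq2^{-j}n$, and we may take a rational $c_j\leq134\min(1,2^{(6-j)/16})$. At most three indices satisfy $1\leq d_j\leq5$. Hence
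\[t\leq\sum_jc_j\leq134\Big(3+6+\frac1{1-2^{-1/16}}\Big)<4400.\qedhere\]
\end{proof}

We say that an effective $\Q$-divisor {\em isolates} $x$ if the corresponding pair is not lc at $x$ but is klt on a punctured neighborhood of $x$.

\begin{rema}\label{tie}\upshape
Suppose that $X$ is smooth, that $(X,\Delta)$ is lc at $x$, and that $\{x\}$ is an lc center. Let $G$ be a general hyperplane section through $x$. For a large constant $C$ and all small $\delta>0$, the pair $(X,(1-\delta)\Delta+C\delta G)$ is not lc at $x$, and it is klt on a punctured neighborhood by Bertini's theorem. Increasing the coefficients slightly, we get a $\Q$-divisor $\Delta'\geq(1-\delta)\Delta$ which isolates $x$ and is numerically as close to $\Delta$ as we wish.
\end{rema}

\begin{proof}[Proof of Theorem 1]
Let $m\geq10^4$ and $y\notin\Sigma$. By Proposition \ref{point} and Remark \ref{tie}, some $\Delta_y$ isolates $y$, with $4400K_S-\Delta_y$ ample. Nadel vanishing gives $H^1(S,\cO_S(mK_S)\otimes\cJ(\Delta_y))=0$, so $y$ is not a base point of $|mK_S|$.

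Let $x\notin\Sigma$ be another point. If $(S,\Delta_y)$ is not klt at $x$, set $\Delta'=\Delta_y$. Otherwise apply Proposition \ref{point} with $B=\Delta_y$, and then Remark \ref{tie}. This gives a divisor $\Delta'$ which isolates $x$ and is not lc at $y$.

In both cases $8800K_S-\Delta'$ is ample, both points lie in the zero locus of $\cJ(\Delta')$, and one of them is isolated in it. By Nadel vanishing, some section of $mK_S$ vanishes at exactly one of the two points. Thus $\phi_{mK_S}$ is injective on $S\setminus\Sigma$. Since $\Sigma$ is a countable union of proper subvarieties, it is birational.
\end{proof}

We turn to Lemma \ref{half}. A {\em valuation at $x$} will be a quasi-monomial valuation, possibly trivial, whose closed center contains $x$. We begin with a lemma which allows us to add valuations. The use of the summation formula for this purpose comes from \cite{XZ}.

\begin{lemm}\label{add}
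Let $X$ be smooth, let $(X,B')$ be klt at $x$ with log discrepancy function $A$, and let $D_1,\dots,D_N$ be effective divisors. Given valuations $v,w$ at $x$ and $\eta>0$, there is a valuation $u$ at $x$ with
$$A(u)\leq A(v)+A(w)+\eta,\qquad u(D_i)\geq v(D_i)+w(D_i)-\eta\quad\text{for all }i.$$
\end{lemm}

\begin{proof}
Choose rational numbers $0\leq\mu_i\leq v(D_i)+w(D_i)$ and $a\geq A(v)+A(w)$ within $\eta$ of these bounds. We discard the indices with $\mu_i=0$; if none is left, the trivial valuation works. Let $M$ be a positive integer such that all $M/\mu_i$ are integers, and set $\mathfrak c=\sum_i\cO_X(-\frac M{\mu_i}D_i)$. The summation formula (\cite{T}, \cite{JM}) gives
$$\cJ\big(B',\mathfrak c^{a/M}\big)\subset\sum_{\lambda_i\geq0,\ \sum\lambda_i=a}\cJ\Big(B'+\sum_i\frac{\lambda_i}{\mu_i}D_i\Big).$$
(If $B'$ is not rational, increase its coefficients slightly. The left side does not change.)

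The values of $v$ and $w$ on $\sum\frac{\lambda_i}{\mu_i}D_i$ add up to at least $a\geq A(v)+A(w)$. So none of the pairs on the right is klt at $x$, and the left side vanishes at $x$. There is therefore a divisorial valuation $u$ at $x$ with $0<A(u)\leq\frac aMu(\mathfrak c)$. Rescale it so that $u(\mathfrak c)=M$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{half}]
Write $L=cH$, where $H$ is very ample and embeds $X$ as a proper subvariety of a projective space. Let $R=\bigoplus R_j$ be the homogeneous coordinate ring, and set $h_W(j)=\dim(R/I_W)_j$.

\medskip
{\em Step 1: two uniform estimates.} For all large $t$, and for all $W$ as in the statement simultaneously,
\begin{equation}\label{low}
k!\,h_W(t)\geq(6.9\,kt/c)^k.
\end{equation}
Indeed, a general projection maps $W$ birationally onto a hypersurface of $\P^{k+1}$ of degree at least $b=\lceil(7k/c)^k\rceil$. Hence $h_W(t)\geq\binom{t+k+1}{k+1}-\binom{t-b+k+1}{k+1}$, and the right side is $bt^k/k!+O(t^{k-1})$ and depends on $W$ only through $k$.

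Next, there is an integer $m_1$ such that, for every homogeneous ideal $J\supset I_Z$, all $m>m_1$ and all $t\geq0$,
\begin{equation}\label{up}
\dim(R/J)_{m+t}\leq\Big(1+\frac t{m-m_1}\Big)^d\dim(R/J)_m.
\end{equation}
To see this, make $R/I_Z$ a finite module over a polynomial ring $P$ in $d+1$ linear forms, with generators of degree at most $m_1$. Then $(R/J)_{\geq m_1}$ has a filtration whose quotients have the form $(P/\mathfrak a)(-m_1)$. Passing to initial ideals, we may take $\mathfrak a$ monomial. Let $\ell_j$ be the number of monomials of degree $j$ outside $\mathfrak a$. Counting their divisions by one variable, with multiplicity the exponent of that variable, gives $(j+1)\ell_{j+1}\leq(j+d+1)\ell_j$. Thus $\ell_{j+1}\leq(1+1/j)^d\ell_j$, and (\ref{up}) follows.

Now fix a multiple $m>m_1$ of $d$ so large that
\begin{itemize}
\item (\ref{low}) holds for $t\geq m/2$;
\item $I_Z$ is generated in degrees at most $m$;
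\item $\exp(m/(m-m_1))\leq2.75$ and $c/(2m)\leq0.05$.
\end{itemize}
Set $N=\dim R_m$. These choices do not depend on $\eps$.

\medskip
{\em Step 2: minimization.} The pair $(X,B')$, with $B'=(1-\eps)B$, is klt at $x$. Let $A$ be its log discrepancy function. For a valuation $v$ and a basis ${\bf s}=(s_1,\dots,s_N)$ of $R_m$, set
$$\Phi(v,{\bf s})=A(v)+\frac cm\log\sum_ie^{-v(s_i)}.$$
We minimize $\Phi$ over all bases and all valuations at $x$.

For fixed $\bf s$, take a log resolution of $B'$, the $\Div(s_i)$ and the ideal of $x$. Retraction to the monomial valuations of this resolution preserves the $v(s_i)$, does not increase $A$, and can only enlarge the center. We are thus minimizing a continuous function on finitely many simplicial cones, on which $A$ is linear and positive away from $0$. Some $s_i$ does not vanish at $x$, so $\Phi\geq A$ and the minimum is attained. By generic simultaneous resolution and Noetherian induction on the variety of bases, only finitely many minimum values occur. Hence there is a global minimum $\Phi_0=\Phi(v,{\bf s})$. Let $W$ be the center of $v$.

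For any minimizing pair $(v,{\bf s})$, set
$$p_i=\frac{e^{-v(s_i)}}{\sum_je^{-v(s_j)}},\qquad\Delta=\frac cm\sum_ip_i\Div(s_i)\equiv L.$$
Let $w$ be a valuation at $x$ and $\tau>0$. Lemma \ref{add}, applied to $v$ and $\tau w$, gives
$$\Phi_0\leq A(v)+\tau A(w)+\frac cm\log\sum_ie^{-v(s_i)-\tau w(s_i)}.$$
Differentiating at $\tau=0$, we obtain
\begin{equation}\label{lc}
w(\Delta)\leq A(w).
\end{equation}
Rescaling $v$ shows that $v(\Delta)=A(v)$. So $(X,B'+\Delta)$ is lc at $x$, and $W$ is an lc center unless $v$ is trivial. It remains to prove that $\dim W\leq d/2$ for small $\eps$.

\medskip
{\em Step 3: growth.} Let $J_\tau\subset R$ be the homogeneous ideal spanned by the sections with $v(s)>\tau$, and set
$$\Lambda_j=\int_0^\infty\dim(R/J_\tau)_j\,e^{-\tau}d\tau.$$
For every basis of $R_j$ we have $\sum e^{-v(s_i)}\geq\Lambda_j$, with equality if the basis is adapted to the filtration $J_\bullet$. In particular, $(v,{\bf s})$ is minimizing for every adapted basis $\bf s$ of $R_m$, and $\Lambda_m\geq1$.

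Let $\nu$ be the value of $v$ on the ideal of $Z$, with $\nu=\infty$ if $Z=X$. If $Z\neq X$, let $E$ be an lc place of $(X,B)$ with center $Z$. Then $A(E)=\eps A_X(E)$. Choose an adapted basis which contains a basis of $(I_Z)_m$. One of its members lies in $I_Z$ and has value $\nu$, hence weight $p_i\geq e^{-\nu}/N$. By (\ref{lc}) for the order along $E$,
$$\frac c{mN}e^{-\nu}\leq\eps A_X(E).$$
For small $\eps$ we therefore have $e^{-\nu}\dim R_{2m}\leq0.01$. In particular $\nu>0$, so $W\subset Z$.

Assume now that $k=\dim W>d/2$, and set $t=km/d\in[m/2,m]$. For $\tau<\nu$ we have $J_\tau\supset I_Z$, and (\ref{up}) applies. It follows that
\begin{equation}\label{growth}
\Lambda_{m+t}\leq2.75^k\Lambda_m+0.01\leq2.8^k\Lambda_m.
\end{equation}

\medskip
{\em Step 4: variation at a general point of $W$.} The valuation $v$ is monomial along a stratum $T$ of the resolution of Step 2. Take a general point of $T$, with image $y\in W$. Choose local coordinates $(\xi,z,\zeta)$ there such that the $\xi_i$ define the components through $T$, and such that $z_1,\dots,z_k$ are pulled back from functions on $X$ which restrict to coordinates on $W$ at $y$. Write $v(a)$ for $v(\xi^a)$.

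Order the monomials $\xi^az^\alpha\zeta^\beta$ by $v(a)$, then by $|\alpha|$, then by $|\beta|$, then lexicographically. Let $\Omega_j$ be the set of lowest exponents of the nonzero elements of $R_j$. Then $\Omega_m+\Omega_t\subset\Omega_{m+t}$. Choosing one section for each exponent gives an adapted basis of $R_j$, so
$$\Lambda_j=\sum_{(a,\alpha,\beta)\in\Omega_j}e^{-v(a)}.$$
A section of $R_t$ outside $I_W$ restricts on $T$ to a nonzero function of $z$ alone. Hence $\Omega_t$ contains $h_W(t)$ exponents of the form $(0,\alpha,0)$. If $N_{a,\beta}$ denotes the number of $\alpha$ with $(a,\alpha,\beta)\in\Omega_m$, we get
$$\Lambda_{m+t}\geq h_W(t)\sum_{N_{a,\beta}>0}e^{-v(a)}.$$

Let ${\bf E}$ denote the expectation on $\Omega_m$ for the probabilities $e^{-v(a)}/\Lambda_m$. By (\ref{growth}), ${\bf E}(1/N_{a,\beta})\leq2.8^k/h_W(t)$. Jensen's inequality and (\ref{low}) give
$${\bf E}\big((k!\,N_{a,\beta})^{1/k}\big)\geq\frac{6.9\,kt}{2.8\,c}.$$
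The mean of $|\alpha|$ over any $\ell$ distinct points of $\N^k$ is at least $\frac k{k+1}(k!\,\ell)^{1/k}-\frac k2$: compare the union of the unit cubes at these points with the standard simplex of the same volume. Finally, $d(k+1)\leq(2k-1)(k+1)\leq\frac94k^2$. Therefore
\begin{equation}\label{gain}
\frac cm{\bf E}|\alpha|\geq k\Big(\frac{6.9\,k^2}{2.8\,d(k+1)}-\frac c{2m}\Big)\geq k\Big(\frac{6.9}{6.3}-0.05\Big)>k.
\end{equation}

Let $v_\tau$ be the monomial valuation obtained from $v$ by giving weight $\tau>0$ to each $z_i$. Its center on $X$ is $y$, and $A(v_\tau)=A(v)+k\tau$. For small $\tau$, a section with lowest exponent $(a,\alpha,\beta)$ has value $v(a)+\tau|\alpha|$. By (\ref{gain}), the basis $\bf s$ attached to $\Omega_m$ satisfies $\Phi(v_\tau,{\bf s})<\Phi_0$ for small $\tau$.

\medskip
{\em Step 5: specialization.} Let $U\ni x$ be the open set where $(X,B')$ is klt. Consider rational numbers $a>0$ and $\mu_1\geq\dots\geq\mu_N\geq0$ with
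$$a+\frac cm\log\sum_ie^{-\mu_i}<\Phi_0.$$
Comparison with the trivial valuation shows that $\mu_1>0$. Let $U_{a,\mu}$ be the set of $y\in U$ for which some valuation $u$ at $y$ and some basis satisfy $A(u)\leq a$ and $u(s_i)\geq\mu_i$ for all $i$.

For a complete flag $F_1\subset\dots\subset F_N=R_m$, with base ideals $\mathfrak b_i$, set $\mathfrak c_F=\sum_{\mu_i>0}\mathfrak b_i^{M/\mu_i}$, where $M$ is sufficiently divisible. Then $y\in U_{a,\mu}$ if and only if $(X,B',\mathfrak c_F^{a/M})$ is not klt at $y$ for some flag. Failure to be klt is a Zariski closed condition on $(y,F)$, by semicontinuity of log canonical thresholds (\cite{DK}, \S3). The flag variety is proper, so $U_{a,\mu}$ is closed in $U$.

By Step 4, these countably many closed sets cover a dense open subset of $W$. One of them must contain $W\cap U$, hence $x$. This contradicts the definition of $\Phi_0$.
\end{proof}

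\section{Degrees of subvarieties of $S$}

We now prove Lemma \ref{deg}. Let $G=\Aut(D)^0$, and let $K$ be the stabilizer of a point $o\in D$. Let $\check D\supset D$ be the compact dual, which is homogeneous under $G_\C$ and under a compact form $G_c\supset K$.

The $G_c$-invariant forms on $\check D$ and the $G$-invariant forms on $D$ are closed, and both are identified with the $K$-invariant alternating forms at $o$. This defines a ring homomorphism
$$\Theta:H^*(\check D,\R)\longrightarrow H^*(S,\R).$$
The bundles attached to a representation of $K$ have opposite curvatures on $D$ and $\check D$. So $\Theta$ sends the Chern classes of such a bundle to those of the dual of the corresponding bundle on $S$. This is Hirzebruch's proportionality principle. In particular $\Theta(c_1(\check D))=K_S$.

\begin{lemm}\label{pos}
Let $Y\subset\check D$ be a subvariety of codimension $k$, and let $W\not\subset\Sigma$ be a subvariety of $S$ of dimension $k$. Then $\int_W\Theta[Y]>0$.
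\end{lemm}

The proof uses the following case of Theorem 1.1 in \cite{MPT}, whose statement is unchanged by finite \'etale covers.

\begin{theo}[Mok--Pila--Tsimerman]\label{ax}
Let $q:D\to S$ be the uniformization of a connected Shimura variety. Let $Y\subset\check D$ and $W\subset S$ be subvarieties with $\dim Y+\dim W=\dim S$. Then the image of every positive-dimensional analytic component of $Y\cap q^{-1}(W)$ lies in a proper weakly special subvariety.
\end{theo}

\begin{proof}[Proof of Lemma \ref{pos}]
If $D$ is a ball, $\Theta[Y]$ is a positive multiple of $K_S^k$. We may therefore assume that $S$ is a Shimura variety.

The invariant form representing $[Y]$ is the average $\omega=\int_{G_c}[gY]\,dg$. Integrate along the fibers of the submersion $G_c\times Y_{\rm reg}\to\check D$. We find that $\omega_o$ is an integral, against a positive density on the set of $(g,y)$ with $gy=o$, of the forms $i^{k^2}\psi\wedge\bar\psi$, where $\psi$ generates the determinant of the conormal space of $gY$ at $o$. Hence $\omega_o$ is nonnegative on each complex $k$-plane, and vanishes on it only if no $G_c$-translate of $Y_{\rm reg}$ through $o$ is transverse to that plane.

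In that case no $G_\C$-translate through $o$ is transverse to it either. Indeed, such a translate is the image of a $G_c$-translate under the stabilizer of $o$ in $G_\C$. This stabilizer acts on the tangent space through $K_\C$, in which $K$ is Zariski dense. By $G$-invariance, the same statements hold at each point of $D$ for the form representing $\Theta[Y]$.

It follows that $\int_W\Theta[Y]\geq0$. Assume that the integral vanishes. Choose a point of $W_{\rm reg}\setminus\Sigma$, a lift $z_0\in D$, and a small neighborhood $U$ of $z_0$ in $q^{-1}(W)$. No $G_\C$-translate of $Y_{\rm reg}$ meets $U$ transversally at any point. The complex manifold
$$I=\{(z,g)\in U\times G_\C\mid z\in gY_{\rm reg}\}$$
surjects onto $U$, and the differential of $I\to G_\C$ has the nonzero kernel $T_zU\cap T_z(gY)$ at each point. By upper semicontinuity of fiber dimension, its fibers have positive dimension at each point. So some $U\cap gY$ has positive dimension at $z_0$. Theorem \ref{ax} gives $q(z_0)\in\Sigma$, a contradiction.
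\end{proof}

To turn positivity into a lower bound, we need effective classes on $\check D$ which are small and become integral on $S$. Write $D=D_1\times\dots\times D_h$ with $D_a$ irreducible of dimension $n_a$.

Each $\check D_a$ has a standard equivariant embedding in the Grassmannian of $r$-planes of a vector space $V_a$. Let $E_a$ be the dual of the tautological subbundle, and write $c_1(\check D_a)=\kappa_a c_1(E_a)$. The data are as follows; the last column is a partition $\Pi_a$ of $n_a$.
$$
\begin{array}{c|c|c|c|c|c}
\text{type}&n_a&\dim V_a&\text{rank }E_a&\kappa_a&\Pi_a\\ \hline
{\rm I}_{r,s}&rs&r+s&r&r+s&(s^r)\\
{\rm II}_r,\ r\geq5&r(r-1)/2&2r&r&r-1&(r-1,\dots,1)\\
{\rm III}_r,\ r\geq2&r(r+1)/2&2r&r&r+1&(r,\dots,1)\\
{\rm IV}_s,\ s\geq3&s&s+2&1&s&(s)\\
{\rm V}&16&27&1&12&(16)\\
{\rm VI}&27&56&1&18&(27)
\end{array}
$$
Set $N_a=\dim V_a$. In all cases $N_a\leq3n_a$.

Since $E_a$ is globally generated, its Schur classes $s_\lambda(E_a)$ are effective or zero. They are nonzero for $\lambda\subset\Pi_a$. By Pieri's rule it is enough to check this for $\lambda=\Pi_a$, and only types II and III need an argument. There, the varieties of isotropic $r$-planes have classes
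$$c_{\rm top}(\Sym^2E)=2^rs_{(r,\dots,1)}(E),\qquad c_{\rm top}(\textstyle\bigwedge^2E)=s_{(r-1,\dots,1)}(E)$$
in the Grassmannian, and $\Pi_a$ is the complementary partition. (In type II there are two components, exchanged by the orthogonal group.)

The bundle $E_a$ need not descend to $S$, because $\Gamma$ acts on $V_a$ only projectively. The resulting denominators are small.

\begin{lemm}\label{int}
Let $I\subset\{1,\dots,h\}$, let $\lambda_a$ be partitions, and let $\gamma$ be an integral cohomology class on $S$. For every subvariety $W$, the number
$$\int_W\gamma\cdot\prod_{a\in I}N_a\,\Theta(s_{\lambda_a}(E_a))$$
is an integer.
\end{lemm}

\begin{proof}
Consider the flat bundle
$$\pi:P=\Gamma\backslash\Big(D\times\prod_{a\in I}\P(V_a)\Big)\longrightarrow S,$$
where $\P(V_a)$ is the space of lines. Let $T_a$ be the tangent bundle along $\P(V_a)$, and set $\eta_a=c_1(T_a)/N_a$. Scalars act trivially on $E_a^\vee\otimes\cO(1)$ and on $V_a\otimes\cO(1)$, so these bundles descend to bundles $\cE_a$ and $\cV_a$ on $P$.

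After twisting by $\det T_a^{-1}$, their $N_a$-th tensor powers are the pull-backs of the bundles on $S$ defined by $(E_a^\vee)^{\otimes N_a}$ and $V_a^{\otimes N_a}$. The second is flat. Taking $N_a$-th roots of Chern characters, we get
$$\ch(\cE_a)=\pi^*\Theta(\ch E_a)\,e^{\eta_a},\qquad\ch(\cV_a)=N_ae^{\eta_a}.$$
The Euler sequence $0\to\cO_P\to\cV_a\to T_a\to0$ now gives $\eta_a^{N_a}=0$ and $c_{N_a-1}(T_a)=N_a\eta_a^{N_a-1}$. The number in the lemma is therefore equal to
$$\int_{\pi^{-1}(W)}\pi^*\gamma\cdot\prod_{a\in I}s_{\lambda_a}(\cE_a)\,c_{N_a-1}(T_a),$$
which is an integer.
\end{proof}

\begin{lemm}\label{hook}
For $1\leq j\leq n_a$, there is a partition $\lambda\subset\Pi_a$ of $j$ whose hook lengths are all at most $3\kappa_a\sqrt{j/n_a}$.
\end{lemm}

\begin{proof}
Set $\sigma=\sqrt{j/n_a}$. In type I, take $\lambda$ inside the rectangle with sides $\lceil r\sigma\rceil$ and $\lceil s\sigma\rceil$. Its hook lengths are at most $\kappa_a\sigma+1$, and $\kappa_a\sigma\geq2$.

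In types II and III, take $\lambda$ inside the smallest staircase $(b,\dots,1)$ with at least $j$ boxes. Its hook lengths are at most $2b-1\leq\sqrt{8j}$, and $\kappa_a\geq\sqrt{n_a}$.

In the other types, $\lambda=(j)$ and $j\leq n_a\sigma\leq\frac32\kappa_a\sigma$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{deg}]
For $0\leq j\leq n_a$, define a nonzero effective class $\tau_{a,j}$ on $\check D_a$ and a number $b_{a,j}\geq1$ by
$$
\begin{array}{lll}
\tau_{a,j}=c_1(\check D_a)^j,&b_{a,j}=1&\text{if }j\leq2,\\
\tau_{a,j}=N_as_\lambda(E_a),\quad&b_{a,j}=(n_a/j)^{(j-2)/2}\quad&\text{if }j\geq3,
\end{array}
$$
where $\lambda$ is given by Lemma \ref{hook}.

\medskip
{\bf Claim:} the class $\frac1{j!}c_1(\check D_a)^j-7^{-j}b_{a,j}\tau_{a,j}$ is effective or zero.
\medskip

This is clear for $j\leq2$. In general, by the hook length formula, $c_1(E_a)^j/j!$ is the sum of the classes $s_\mu(E_a)$ with $|\mu|=j$, each divided by the product of the hook lengths of $\mu$. For $j\geq3$, the coefficient of $\tau_{a,j}$ in the resulting expansion of $c_1(\check D_a)^j/j!$ is thus at least
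$$\frac{(n_a/j)^{j/2}}{3^j\cdot3n_a}=\frac{b_{a,j}}{3^j\cdot3j}\geq7^{-j}b_{a,j}.$$
This proves the Claim.

\medskip
Let $0\leq k_a\leq n_a$ with $\sum k_a=k$. By Lemmas \ref{pos} and \ref{int}, the number $\int_W\Theta(\prod_a\tau_{a,k_a})$ is a positive integer. Expanding $K_S^k$ and using the Claim and Lemma \ref{pos}, we obtain
\begin{equation}\label{sum}
\frac{K_S^k\cdot W}{k!}\geq7^{-k}\sum_{(k_a)}\prod_ab_{a,k_a}.
\end{equation}
Each term of the sum is at least $1$, which gives the first inequality.

For the second, let $k\geq4$ and $\rho=\sqrt{n/k}$. We must show that the sum in (\ref{sum}) is at least $(\rho/8)^{k/8}$, and we may assume $\rho>8$.

If $h\geq k\rho$, the sum has at least $\binom hk\geq\rho^k$ terms, and we are done.

If $h<k\rho$, the factors with $n_a<\rho/2$ have total dimension less than $n/2$. For each of the other factors set $l_a=\lfloor8n_a/\rho\rfloor$. Then $4\leq l_a\leq n_a$ and $\sum l_a\geq2n/\rho\geq k$. So we can choose $(k_a)$, supported on these factors, with $k_a\leq l_a$ for all $a$ and $k_a\in\{0,l_a\}$ for all but at most one $a$. We then have
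$$\sum_a\max(k_a-2,0)\geq\frac k2-1\geq\frac k4,$$
and $n_a/k_a\geq\rho/8$ whenever $k_a\neq0$. The corresponding term of (\ref{sum}) is at least $(\rho/8)^{k/8}$.
\end{proof}

\section{Examples}

The first example lists some varieties covered by Theorem 2. The other two show that uniform bounds fail under weaker hypotheses.

\begin{exam}\upshape
Let $S_0$ be a compact connected Shimura variety of neat level. The images of its lattice in the $\Q$-simple factors of the adjoint group are neat, hence torsion-free. So $S_0$ is a finite \'etale cover of a product of irreducible locally symmetric varieties.

By Theorem 2, $\phi_{mK_X}$ is birational for $m\geq10^4$ whenever $X\to S_0$ is surjective and generically finite, and in particular for $X=S_0$. The theorem also applies to any $X$ which dominates $S_0$ through a generically finite map to an abelian scheme over $S_0$.
\end{exam}

\begin{exam}\upshape
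Ampleness of the canonical bundle is not enough in Theorem 1. Let $\pi:X\to\P^n$ be a double cover branched along a smooth hypersurface of degree $2n+4$. Then $\omega_X=\pi^*\cO(1)$ and $\pi_*\omega_X^m=\cO(m)\oplus\cO(m-n-2)$. So $\phi_{mK_X}$ factors through $\pi$ for $m\leq n+1$.
\end{exam}

\begin{exam}\upshape
In Theorem 2, it is not enough that a finite \'etale cover of $X$ satisfy the hypothesis. By \cite{AK}, the symmetric group $\mathfrak S_n$ acts freely by affine maps on some real torus $T$. Identify $T\times T$ with $H_1(T,{\bf Z})\otimes(\C/{\bf Z}[i])$, and let $\mathfrak S_n$ act on the second factor through the linear part of its action. We get a free holomorphic action on an abelian variety. On the square $A$ of this abelian variety, the action is free and preserves the volume form.

Let $C$ be a curve of genus $2$ and set $X=(C^n\times A)/\mathfrak S_n$. Then $\kappa(X)=n$, and the \'etale cover $C^n\times A$ satisfies the hypothesis of Theorem 2. But for odd $m\geq3$,
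$$H^0(X,mK_X)=\textstyle\bigwedge^nH^0(C,mK_C),$$
which is zero when $2m-1<n$.
\end{exam}

\section{Pluricanonical maps of varieties over a locally symmetric base}

In this section, $S$ is a nonempty product of irreducible locally symmetric varieties $S_b$. The following theorem combines Proposition \ref{point} with Viehweg's weak positivity, along the lines of \cite{K1}, \S4. The fibers may be disconnected.

\begin{theo}\label{lift}
Let $f:X\to S$ be a surjective morphism from a smooth projective variety, and let $m\geq10^4$. For general points $s,s'\in S$, the restriction map
$$H^0(X,mK_X)\longrightarrow H^0(X_s,mK_{X_s})\oplus H^0(X_{s'},mK_{X_{s'}})$$
is surjective.
\end{theo}

\begin{proof}
We may assume that the target is nonzero. By flattening (\cite{V}, Lemma 7.3), $f$ has a birational model $g:X'\to S'$, with $X'$ and $S'$ smooth and with birational morphisms $X'\to X$ and $\sigma:S'\to S$, such that every divisor whose image in $S'$ has codimension at least $2$ is exceptional over $X$.

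Let $H$ be ample on $S'$. Since $K_{S'}$ is big, we can write $K_{S'}\sim_\Q\frac1aH+F_1$, with $a$ a positive integer and $F_1$ effective. Set $F_0=F_1+(m-2)K_{S'/S}$.

The sheaf $\cF=g_*\omega_{X'/S'}^m$ is weakly positive (\cite{V}, Theorem III). So for some $b>0$, the sheaf $(\Sym^{ab}\cF)^{\vee\vee}\otimes\cO(bH)$ is generated by its global sections on a dense open set $U$. By multiplication, these sections define a linear subsystem of
$$|abm(K_{X'/S'}+E)+b\,g^*H|,$$
for some effective divisor $E$ which is exceptional over $X$ and does not dominate $S'$. Let $G$ be a general member, and set $B=\frac{m-1}{abm}G$.

We shrink $U$ so that, over $U$:
\begin{itemize}
\item $\sigma$ is an isomorphism, and $E$ and $F_0$ are zero;
\item $g$ is smooth, and $\cF$ is locally free and commutes with base change;
\item some log resolution of $B$ is smooth over $U$, as are all its strata.
\end{itemize}
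Let $\mathfrak a$ be the relative base ideal of $mK_{X'}$. Over $U$, our linear system has base ideal $\mathfrak a^{ab}$, so
\begin{equation}\label{base}
\cJ(B)=\cJ(\mathfrak a^{(m-1)/m})\supset\mathfrak a.
\end{equation}
Surjectivity is an open condition on $U\times U$, so it is enough to prove it for one pair of points.

\medskip
{\bf Claim:} there are distinct points $s,s'\in U$ and a $\Q$-divisor $\Delta$ on $S$ which isolates both, with $8800K_S-\Delta$ ample.
\medskip

Assume the Claim, and set $B_1=B+g^*(F_0+\sigma^*\Delta)$. Then
$$(m-1)(K_{X'}+E)-B_1\sim_\Q g^*\Big(\sigma^*\big((m-2)K_S-\Delta\big)+\frac1{am}H\Big)$$
is the pull-back of an ample $\Q$-divisor. Consider the sheaves
$$\cG=g_*\big(\cO(mK_{X'}+(m-1)E)\otimes\cJ(B_1)\big)\subset\cG_0=g_*\cO(mK_{X'}+(m-1)E).$$
Koll\'ar's vanishing theorem (\cite{K2}, Chapter 10) states that the sheaf $g_*(\cO(K_{X'}+M)\otimes\cJ(B_1))$ has no higher cohomology whenever $M-B_1$ is $\Q$-linearly equivalent to such a pull-back. Hence $H^1(S',\cG)=0$.

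Over the part of $U$ where $(S,\Delta)$ is klt, the relative log smoothness gives $\cJ(B_1)=\cJ(B)$. There $\cG=\cG_0$, by (\ref{base}). On the other hand, $\cJ(B_1)\subset\cJ(\Delta)\cdot\cO_{X'}$ over $U$, so local sections of $\cG$ vanish on the fibers over $s$ and $s'$.

Thus $\cG_0/\cG$ has direct summands supported at $s$ and at $s'$, which surject onto $H^0(X'_s,mK_{X'_s})$ and $H^0(X'_{s'},mK_{X'_{s'}})$. Their sections lift to $H^0(S',\cG_0)$, which equals $H^0(X,mK_X)$ because $E$ is exceptional. The general fibers of $g$ and $f$ are birational, so the theorem follows.

\medskip
It remains to prove the Claim. Call $s\in U$ {\em good} if each coordinate $s_b$ lies outside the set $\Sigma$ of $S_b$. For such a point, apply Proposition \ref{point} on each factor with zero boundary, and add the pull-backs of the resulting divisors. A product of log resolutions shows that the sum is lc at $s$ and has $\{s\}$ as an lc center. Remark \ref{tie} gives a divisor $\Delta_s$ which isolates $s$, with $4400K_S-\Delta_s$ ample.

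Let $T$ be a countable Zariski dense set of good points. Choose a good point $s'$ outside the supports of all the $\Delta_s$ with $s\in T$, and then choose $s\in T$ outside the support of $\Delta_{s'}$. The divisor $\Delta=\Delta_s+\Delta_{s'}$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem 2]
Let $F$ be a component of a general fiber. By \cite{JLT}, Theorem A, $|4K_F|$ induces the Iitaka fibration of $F$. Since $F$ has maximal Albanese dimension, $H^0(F,K_F)\neq0$, so the same holds for $|mK_F|$ for all $m\geq4$. This settles the case where $S$ is a point.

Otherwise, let $m\geq10^4$. By Theorem \ref{lift}, $\phi_{mK_X}$ separates general fibers of $f$, separates the components of a general fiber, and restricts to $\phi_{mK_F}$ on each component $F$. Its general fibers are therefore the general fibers of the Iitaka fibrations of the varieties $F$. This description does not depend on $m$. Hence $\phi_{mK_X}$ is birationally equivalent to $\phi_{m'K_X}$ for all multiples $m'$ of $m$, and is a model of the Iitaka fibration of $X$.
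\end{proof}

\begin{rema}\upshape
The first assertion of Theorem 1 in \cite{J} extends as well, for large $m$. Let $X$ be as in Theorem 2, and let $\pi:X_1\to X$ be a surjective generically finite morphism from a smooth projective variety, with $P_m(X_1)=P_m(X)$ for some $m\geq10^4$. Then $\phi_{mK_{X_1}}=\phi_{mK_X}\circ\pi$, and Theorem 2 applies to both varieties. So $\pi$ induces a birational map between their Iitaka models.
\end{rema}

\end{document}
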